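# KRYMI: Minimax Optimal Inference for Latent Responses and Sparse Principal Components

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sparse singular vectors are interpreted through their individual entries, so those entries need confidence intervals. Existing debiasing methods supply them when the sparsity is well below the square root of the sample size. In this paper we determine the shortest possible intervals throughout the range where the singular vectors can be estimated, for multi-response regression with a well-conditioned design and for the sparse spiked covariance model. Suppose that $s$ of $q$ responses are active, and that the strong layers are accompanied by at most $w$ layers that may be arbitrarily weak. In the covariance model with $n$ observations, the minimax length for an eigenvalue or a loading is of order
$$\max_{1\le m\le 2w+2}\Big(\min\{s\log(eq/s),\,q^{1-1/m}\}/n\Big)^{m/2}.$$
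This is sharp up to constants when $s$ is any fixed power of $q$, and up to logarithms in general. There are phase transitions at $s=q^{1/2},q^{2/3},q^{3/4},\ldots$, and undetectable layers change the exponent for the strong ones. The rate is attained by a new method of Krylov moment inference (KRYMI). The lower bound rests on a cavity inequality for chains of hidden vectors. We also show that honest intervals cannot adapt to the rank. When $q\ge n^{1+\zeta}$, root-$n$ intervals exist if and only if $s\log q=O(\sqrt n)$, and they can then be computed in polynomial time.

*Running title*: KRYMI

## 1 Introduction

Many multi-task learning problems are summarized by a few latent layers, each linking some features to a small group of responses. The sparse singular value decomposition (SVD) of a coefficient matrix formalizes this idea [18], and sparse principal component analysis (PCA) is its unsupervised counterpart [10]. Optimal rates for estimating an entire sparse component are well understood [4, 19]. For inference, SOFARI [22] treats left factors and singular values, and SOFARI-R [23] treats the right factors that describe the responses. SOFARI-R assumes a known rank, nearly orthogonal latent factors, and a total sparsity $s$ with $s^{3/2}\log(pq)=o(\sqrt n)$. This leaves a basic question open. How accurately can a singular value or a response loading be inferred when the sparsity is larger and the rank is uncertain?

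In this paper, we answer this question for regression with $p\le n$ covariates and for the spiked covariance model. The answer has three notable features. First, the remainder $s\log q/n$ of one-step debiasing is not the optimal rate once $s$ is well above both $\sqrt n$ and $\sqrt q$. Corrections of arbitrarily high order can be needed. Second, each layer that may be weak adds two terms to the rate. Third, this cost cannot be avoided by first selecting the rank.

In the PCA setting, the closest work is that of Janková and van de Geer [9]. They obtain normal limits for the first sparse component under $s\log q=o(\sqrt n)$ and a sparse inverse Hessian. Without sparsity, linear functionals of eigenvectors are treated in [12] under small effective rank, and in [15] under small eigengaps. Our term $m=2$ corresponds to sparse quadratic functional estimation [1, 5], and is related to the bound of [3] for linear regression. Zhu [24] showed that weak factors obstruct adaptive inference in dense factor models. To our knowledge, the terms $m\ge3$ and their dependence on the rank are new.

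For the upper bound, we estimate moments $W^TA(QA)^{j+1}W$ of the signal matrix $A$ around a pilot subspace, and search for a sparse low-rank matrix that matches them. Unbiased products of independent estimates are a known device [11, 13, 16]. Projecting moments onto a model and comparing them by annihilating polynomials goes back to Prony's method, and is developed for mixtures in [20]. What we add is that the moments of order at most $2w+2$ determine the target stably, whatever the number of strong layers.

The lower bound is the main difficulty. We attach a chain of hidden random vectors to a strong layer and ask whether its last link is present. The first link is easily detected, so a second moment comparison with pure noise fails. We instead show that posterior overlaps decay geometrically along the chain, and then apply the I-MMSE identity [8]. This draws on the cavity method for spiked matrices [6, 14], and the local factors resemble those in the low-degree bounds of [17]. The inequality that we need is nonasymptotic and is proved here in full. Table 1 compares the settings.

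**Table 1: A comparison of KRYMI with earlier methods**

| | SOFARI-R [23] | Debiased sparse PCA [9] | KRYMI |
|---|---|---|---|
| Target layer | Any | First | Any strong layer with an eigengap |
| Undetectable layers | Excluded | Allowed | Up to $w$ |
| Factor orthogonality | Required | Not applicable | Not required |
| Sparsity | $s^{3/2}\log(pq)=o(\sqrt n)$, both sides | $s\log q=o(\sqrt n)$ | $s\log(eq/s)\le c_0n$, right side only |
| $p>n$ | Allowed | Not applicable | Not covered |
| Guarantee | Normal limit | Normal limit | Finite-sample coverage, minimax length |

Section 2 introduces the method, Section 3 presents the theory, and Section 4 discusses its limitations. All proofs are in the Supplementary Material.

## 2 Krylov moment inference for latent responses

### 2.1 Model setting and independent replicates

We study two models for $Y\in\mathbb R^{n\times q}$. The first is the multi-response regression
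$$Y=XC+E,\qquad A=C^TC,\tag{1}$$
where $X\in\mathbb R^{n\times p}$ is fixed and the rows of $E$ are independent $N(0,\Sigma_e)$. The second is the spiked covariance model, in which
$$\text{the rows of }Y\text{ are independent }N(0,I_q+A).\tag{2}$$
In model (2) we put $p=n$.

Let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $A$, padded with zeros, and let $v_k$ be a unit eigenvector for $\lambda_k$. In model (1), these are the squared singular values and the right singular vectors of $C$. The target is
$$\theta(A)=\lambda_k\qquad\text{or}\qquad\theta(A)=|a^Tv_k|,$$
where $a$ is a given unit vector. The absolute value removes the arbitrary sign of $v_k$. For the first target, take $a=e_1$ in the procedures below.

Fix integers $1\le k\le r$ and $w\ge0$, a constant $K\ge r+1$, and a level $\alpha\in(0,1/2)$. Let $\mathcal A_w$ consist of the positive semidefinite $q\times q$ matrices with at most $s$ nonzero rows such that
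$$\operatorname{rank}A\le r+w,\qquad K^{-1}\le\lambda_r\le\lambda_1\le K,\qquad\min_{i\ne k}|\lambda_i-\lambda_k|\ge K^{-1}.\tag{3}$$
The left singular vectors are unrestricted. We write $\|\cdot\|$ for the Euclidean or spectral norm. Constants in $\lesssim$ and $\asymp$ depend only on $(r,w,K,\alpha)$. Conditions 1 and 2 of Section 3.1 are assumed throughout.

We first construct independent unbiased estimates $S_0,\ldots,S_{2w+2}$ of $A$. In model (2), we take $2w+3$ disjoint subsamples of size $\lfloor n/(2w+3)\rfloor$ and subtract $I_q$ from each sample second moment matrix.

In model (1), the least-squares estimate is $\widehat C=C+(X^TX)^{-1/2}E_1$, where $E_1$ has $p$ independent $N(0,\Sigma_e)$ rows. Put $m=4w+6$ and obtain independent copies $E_2,\ldots,E_m$ of $E_1$. If $\Sigma_e$ is known, they can be simulated. If $mp\le n$, they can be read from the coordinates of $Y$ in an orthonormal basis of the residual space. For an $m\times m$ orthogonal matrix $O$ whose first column has all entries $m^{-1/2}$, set
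$$Z_i=\widehat C+\sqrt m\,(X^TX)^{-1/2}\sum_{l\ge2}O_{il}E_l=C+\sqrt m\,(X^TX)^{-1/2}\sum_{l\ge1}O_{il}E_l .$$
These matrices are independent. We take $S_i$ to be the symmetric part of $Z_{2i+1}^TZ_{2i+2}$.

### 2.2 KRYMI under general sparsity

Put $\bar t=s\log(eq/s)$ and $h(t)=\sqrt{t(t\vee p)}$. For $j\ge0$, define
$$b_j(t)=\frac tn\Big(\frac{h(t)}n\Big)^j,\qquad \nu_j=\frac{\sqrt q}n\Big(\frac{\sqrt{pq}}n\Big)^j.\tag{4}$$
Also put $\epsilon=\sqrt{\bar t/n}$ and $\eta=h(\bar t)/n$, so that $\epsilon^2\le\eta\le\epsilon$. Call $A'\in\mathcal A_w$ *acceptable* if
$$|x^T(S_0-A')x|\le c_1\big(\epsilon\sqrt{x^TA'x}+\eta\big)\tag{5}$$
for every unit vector $x$ that is the sum of a $3s$-sparse vector and a multiple of $a$. Here $c_1$ is a sufficiently large constant.

Choose an acceptable pilot $\widetilde A$ using only $S_0$. Let the columns of $W$ be an orthonormal basis of $\operatorname{range}(\widetilde A)+\operatorname{span}(a)$, and let $Q=I_q-WW^T$. The *Krylov moments* are
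$$G(A)=W^TAW,\qquad M_j(A)=W^TA(QA)^{j+1}W,$$
and we estimate them by
$$\widehat G=W^TS_1W,\qquad\widehat M_j=W^TS_{j+2}QS_{j+1}Q\cdots QS_1W .$$
The next two propositions bound the size of each moment and the error in estimating it.

**Proposition 1.** *Every acceptable $A'$ satisfies $\|A'-\widetilde A\|\lesssim\epsilon$, $\|QA'Q\|\lesssim\eta$, and $\|M_j(A')\|\lesssim b_j(\bar t)$ for $0\le j\le2w$.*

**Proposition 2.** *Put $\sigma_j=n^{-1/2}+\nu_0+\nu_j$. Conditionally on $S_0$, we have $\mathbb E\|\widehat G-G(A)\|^2\lesssim n^{-1}$ and $\mathbb E\|\widehat M_j-M_j(A)\|^2\lesssim\sigma_j^2$ for $0\le j\le2w$.*

Although $\theta$ is not a polynomial, moments beyond $j=2w$ are never needed.

**Proposition 3.** *Any two acceptable matrices $A$ and $A'$ satisfy*
$$|\theta(A)-\theta(A')|\lesssim\|G(A)-G(A')\|+\max_{0\le j\le2w}\|M_j(A)-M_j(A')\|.$$

Accordingly, for a sufficiently large constant $c_2$, choose an acceptable $\widehat A$ such that
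$$\|G(\widehat A)-\widehat G\|\le c_2n^{-1/2},\qquad\|M_j(\widehat A)-\widehat M_j\|\le c_2\sigma_j\quad(0\le j\le2w).\tag{6}$$
The KRYMI estimate is $\widehat\theta=\theta(\widehat A)$. The constraint sets are compact, so both choices can be made measurably. If either set is empty, put $\widehat\theta=0$.

### 2.3 KRYMI$_f$ under strong sparsity

The searches above are combinatorial. For small $s$, the fast variant KRYMI$_f$ combines diagonal screening [10] with a bounded number of truncated power steps [21].

1. Let $I_0$ index the $s$ largest diagonal entries of $S_0$. Let $\bar S$ equal $S_0$ on $I_0\times I_0$ and zero elsewhere. Compute its leading eigenvectors $u_1,\ldots,u_k$.
2. Starting from each of $x_0=u_k$ and $x_0=a$, obtain $x_{i+1}$ by keeping the $s$ entries of $S_0x_i$ that are largest in magnitude, for $0\le i<r+w$.
3. Let $P$ project onto the span of $u_1,\ldots,u_k$, $a$, and all the iterates. Output $\widehat\theta_f=\theta(PS_1P)$.

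## 3 Theoretical properties

### 3.1 Technical conditions

**Definition 1** (Minimax length). A possibly randomized interval is *honest on $\mathcal A_w$* if it covers $\theta(A)$ with probability at least $1-\alpha$ for all model parameters with $A\in\mathcal A_w$. Let $\mathcal L(w',w)$ be the infimum, over such intervals, of the largest expected length on $\mathcal A_{w'}$. Put $\mathcal L_w=\mathcal L(w,w)$.

**Condition 1.** In model (1), $r\le p\le n$, and the eigenvalues of $n^{-1}X^TX$ and $\Sigma_e$ lie in $[K^{-1},K]$. Either $\Sigma_e$ is known, or $p\le n/(4w+6)$.

**Condition 2.** We have $r<s\le q$ and $s\log(eq/s)\le c_0n$, where $c_0=c_0(r,w,K,\alpha)>0$ is sufficiently small.

Condition 1 permits correlations of constant order among the latent factors, and an unknown dense noise covariance. Condition 2 is the usual requirement for estimating a sparse component of bounded strength in model (2) [4].

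### 3.2 Minimax theory of KRYMI

Define
$$\rho_w=n^{-1/2}+\max_{0\le j\le2w}\min\{b_j(\bar t),\nu_j\}.\tag{7}$$
When $p=n$, the substitution $m=j+2$ turns this into the formula in the abstract, up to a factor of two.

**Theorem 1.** *Under Conditions 1 and 2, there is a constant $c$ such that in both models and for every unit vector $a$, the interval $[\widehat\theta-c\rho_w,\widehat\theta+c\rho_w]$ is honest on $\mathcal A_w$.*

The two quantities in (4) are equal at the critical sparsity $t=s_j$, where
$$s_j=\min\big\{q^{(j+1)/(j+2)},\ q^{1/2}p^{j/(2j+2)}\big\}.$$
Put $t_j=s\log(1+s_j/s)$.

**Theorem 2.** *Assume Conditions 1 and 2, and let $\theta$ be $\lambda_k$ or the absolute value of a given entry of $v_k$. In model (2), and in model (1) for every admissible $X$ and $\Sigma_e$,*
$$\mathcal L_w\gtrsim n^{-1/2}+\max_{0\le j\le2w}b_j(t_j).\tag{8}$$
*Every estimator has an error of at least this order, with probability at least $1/4$, at some point of $\mathcal A_w$. Moreover:*

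*(a) We always have $\rho_w/\log^{2w+1}(eq)\lesssim\mathcal L_w\lesssim\rho_w$.*

*(b) If $\zeta\in(0,1)$ and none of $s_0,\ldots,s_{2w}$ lies in $(s/\zeta,\,sq^\zeta)$, then $\mathcal L_w\asymp\rho_w$, with constants depending also on $\zeta$.*

*(c) For $w\ge1$, we have $\mathcal L(w-1,w)\gtrsim n^{-1/2}+\max_{0\le j\le2w-1}b_j(t_j)$.*

Part (b) applies whenever $s$ and $p$ are of the order of fixed powers of $q$, including the critical powers. As an illustration, take model (2) with $q\asymp n^{1.1}$ and $s\asymp n^{0.95}$. The usual remainder $s\log q/n$ is then of order $n^{-0.05}\log n$, while the optimal lengths are as follows.

| $w$ | $0$ | $1$ | $2$ | $\ge3$ |
|---|---|---|---|---|
| $\mathcal L_w$ | $n^{-0.45}$ | $n^{-0.35}$ | $n^{-0.25}$ | $n^{-0.2}\log^4n$ |

Part (c) rules out adaptation to the rank. In this example, an interval that stays valid in the presence of one weak layer must have expected length at least of order $n^{-0.40}$ at some matrix of rank exactly $r$. No rank selection step can recover the known-rank rate $n^{-0.45}$.

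### 3.3 Root-$n$ theory of KRYMI$_f$

**Theorem 3.** *Assume Conditions 1 and 2.*

*(a) If $s\sqrt{\log q}\le c_0\sqrt n$, then $\widehat\theta_f\pm c(n^{-1/2}+\bar t/n)$ is honest on $\mathcal A_w$ for some constant $c$.*

*(b) Let $n\to\infty$ with $q\ge n^{1+\zeta}$ for a fixed $\zeta>0$. For the targets in Theorem 2, $\mathcal L_w=O(n^{-1/2})$ if and only if $s\log q=O(\sqrt n)$. In that case KRYMI$_f$ attains this length in polynomial time.*

Under the planted clique hypothesis, sparse PCA has a gap between its statistical and computational thresholds [2, 7]. Theorem 3 shows that root-$n$ inference has no such gap in this range of dimensions.

## 4 Discussions

We have characterized the accuracy of inference on sparse latent responses and principal components. It depends on how many weak layers the model allows, even when those layers cannot be detected.

Several limitations remain. A logarithmic gap is left when $s$ lies just below a critical value $s_j$. The intervals use the class parameters and have optimal order, but we do not derive sharp constants or limit laws. The general procedure is not polynomial time. We also do not treat designs with $p>n$, diverging rank, or local rates at a loading equal to zero.

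## References

1. Baraud, Y. (2002). Non-asymptotic minimax rates of testing in signal detection. *Bernoulli* 8.
2. Berthet, Q. and Rigollet, P. (2013). Complexity theoretic lower bounds for sparse principal component detection. *COLT*.
3. Cai, T. T. and Guo, Z. (2017). Confidence intervals for high-dimensional linear regression: minimax rates and adaptivity. *Ann. Statist.* 45.
4. Cai, T. T., Ma, Z. and Wu, Y. (2015). Optimal estimation and rank detection for sparse spiked covariance matrices. *Probab. Theory Related Fields* 161.
5. Collier, O., Comminges, L. and Tsybakov, A. B. (2017). Minimax estimation of linear and quadratic functionals on sparsity classes. *Ann. Statist.* 45.
6. El Alaoui, A., Krzakala, F. and Jordan, M. (2020). Fundamental limits of detection in the spiked Wigner model. *Ann. Statist.* 48.
7. Gao, C., Ma, Z. and Zhou, H. H. (2017). Sparse CCA: adaptive estimation and computational barriers. *Ann. Statist.* 45.
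8. Guo, D., Shamai, S. and Verdú, S. (2005). Mutual information and minimum mean-square error in Gaussian channels. *IEEE Trans. Inform. Theory* 51.
9. Janková, J. and van de Geer, S. (2021). De-biased sparse PCA: inference for eigenstructure of large covariance matrices. *IEEE Trans. Inform. Theory* 67.
10. Johnstone, I. M. and Lu, A. Y. (2009). On consistency and sparsity for principal components analysis in high dimensions. *J. Amer. Statist. Assoc.* 104.
11. Koltchinskii, V. and Li, M. (2023). Functional estimation in high-dimensional and infinite-dimensional models. arXiv:2310.16129.
12. Koltchinskii, V., Löffler, M. and Nickl, R. (2020). Efficient estimation of linear functionals of principal components. *Ann. Statist.* 48.
13. Kong, W. and Valiant, G. (2018). Estimating learnability in the sublinear data regime. *NeurIPS*.
14. Lelarge, M. and Miolane, L. (2019). Fundamental limits of symmetric low-rank matrix estimation. *Probab. Theory Related Fields* 173.
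15. Li, G., Cai, C., Poor, H. V. and Chen, Y. (2021). Minimax estimation of linear functions of eigenvectors in the face of small eigen-gaps. arXiv:2104.03298.
16. Robins, J., Li, L., Tchetgen, E. and van der Vaart, A. (2008). Higher order influence functions and minimax estimation of nonlinear functionals. arXiv:0805.3040.
17. Sohn, Y. and Wein, A. S. (2025). Sharp phase transitions in estimation with low-degree polynomials. *STOC*.
18. Uematsu, Y., Fan, Y., Chen, K., Lv, J. and Lin, W. (2019). SOFAR: large-scale association network learning. *IEEE Trans. Inform. Theory* 65.
19. Vu, V. Q. and Lei, J. (2013). Minimax sparse principal subspace estimation in high dimensions. *Ann. Statist.* 41.
20. Wu, Y. and Yang, P. (2020). Optimal estimation of Gaussian mixtures via denoised method of moments. *Ann. Statist.* 48.
21. Yuan, X.-T. and Zhang, T. (2013). Truncated power method for sparse eigenvalue problems. *J. Mach. Learn. Res.* 14.
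22. Zheng, Z., Zhou, X., Fan, Y. and Lv, J. (2024). SOFARI: high-dimensional manifold-based inference. Preprint.
23. Zheng, Z., Zhou, X. and Lv, J. (2025). SOFARI-R: high-dimensional manifold-based inference for latent responses. arXiv:2504.17874.
24. Zhu, Y. (2019). How well can we learn large factor models without assuming strong factors? arXiv:1910.10382.

# Supplementary Material

Section A proves the theorems and propositions. Section B proves the supporting lemmas.

## A Proofs of Theorems 1–3 and Propositions 1–3

### A.1 Proof of Theorem 1

We use the following properties of the replicates.

**Lemma 1.** *For $A\in\mathcal A_w$ and fixed $x,y\in\mathbb R^q$,*
$$\operatorname{Var}(x^TS_iy)\lesssim\frac{x^TAx\,\|y\|^2+y^TAy\,\|x\|^2}n+\frac{p\|x\|^2\|y\|^2}{n^2}\lesssim\frac{\|x\|^2\|y\|^2}n.\tag{A.1}$$
*With probability at least $1-\alpha/2$, the matrix $A$ is acceptable and $\max_i|(S_0-A)_{ii}|\lesssim\sqrt{\log q/n}$.*

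By Lemma 1, Proposition 2 and Markov's inequality, with probability at least $1-\alpha$ the true $A$ is acceptable and satisfies (6). On this event $\widehat A$ exists, and $\|G(\widehat A)-G(A)\|\lesssim n^{-1/2}$. Combining (6) with Proposition 1 gives
$$\|M_j(\widehat A)-M_j(A)\|\lesssim\sigma_j\wedge b_j(\bar t)\le n^{-1/2}+\{\nu_0\wedge b_0(\bar t)\}+\{\nu_j\wedge b_j(\bar t)\}\le2\rho_w,$$
where we used $b_j(\bar t)\le b_0(\bar t)$. Proposition 3 now yields $|\widehat\theta-\theta|\lesssim\rho_w$. This completes the proof of Theorem 1.

### A.2 Proof of Theorem 2

Put $\gamma=(1-2\alpha)/6$. Call two priors $\Pi_0,\Pi_1$ on $\mathcal A_w$ *$\Delta$-separated* if the resulting laws of the data are within $\gamma$ in total variation and, for some number $\theta_*$,
$$\Pi_0(|\theta-\theta_*|\le\Delta)\ge1-\gamma,\qquad\Pi_1(|\theta-\theta_*|\ge2\Delta)\ge1-\gamma .$$
In model (1), the priors are placed on $C$.

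Under $\Pi_0$, an honest interval meets the first set with probability at least $1-\alpha-\gamma$, and the second with probability at least $1-\alpha-2\gamma$. Its expected length under $\Pi_0$ is therefore at least $3\gamma\Delta$. Testing whether $|\widehat\theta-\theta_*|\ge3\Delta/2$ also shows that any estimator errs by at least $\Delta/2$ with probability at least $(1-3\gamma)/2\ge1/4$ under one of the priors.

In model (1) we may reveal $\Sigma_e$. Then $\widehat C$ is sufficient, and its covariance dominates $\bar n^{-1}I$ with $\bar n=K^2n$. The data can thus be simulated from
$$\sqrt{\bar n}\,C+\Xi,\tag{A.2}$$
where $\Xi$ denotes a standard Gaussian matrix. We work with (A.2). In both models we may then permute coordinates so that $a=e_k$.

The base point has eigenvalues $\lambda_i^0=r+1-i$ and singular vectors $e_i$ for $i\le r$. To obtain the term $n^{-1/2}$, change $\lambda_k$ by $\delta n^{-1/2}$. For the loading, take $v_k=e_k\cos\varphi+e_{r+1}\sin\varphi$ with $\varphi=\pi/4$ or $\pi/4+\delta n^{-1/2}$. The Kullback–Leibler divergence is $O(\delta^2)$, so a small constant $\delta$ suffices.

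Write $\beta_j=b_j(t_j)$. We will use the following elementary facts:

- $s_j$ is nondecreasing in $j$, with $s_j\le q$ and $s_j\le h(s_j)\le\sqrt{pq}$.
- $t_j\le s_j\wedge\bar t$.
- $t_j/t_i\le s_j/s_i$ for $i\le j$, by concavity of the logarithm.

**(1). The chain experiment.** Let $\pi_B$ be the law on $\mathbb R^B$ that gives mass $1/2$ to zero and is otherwise uniform on $\{\pm e_1,\ldots,\pm e_B\}$. Fix positive integers $J,s',p',B$, a number $\ell>0$, and a vector $x_0$. Put $t'=s'\ell$. Draw $x_1,\ldots,x_J$ independently as follows.

- For odd $l$, the vector $x_l$ consists of $n_l=s'$ independent blocks with law $\pi_B$.
- For even $l$, it consists of $n_l=p'$ independent scalar blocks with law $\pi_1$. If $t'\le p'$, the law $N(0,1)$ may be used instead.

With independent standard Gaussian noise, we observe
$$Y_l=\sqrt{\kappa_l}\,x_{l-1}x_l^T+\Xi_l,\qquad1\le l\le J.$$
We require $\kappa_1\|x_0\|^2\le\ell$. For $J\ge2$, we take
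$$\kappa_2=\cdots=\kappa_{J-1}=\kappa:=\frac{\sqrt{t'(t'\vee p')}}{16s'p'},\qquad\kappa_J=\tau\in[0,\kappa].$$
Let $P_\tau$ be the law of $(Y_1,\ldots,Y_J)$. Put $\mu=s'/B$ and $\Lambda=\kappa^2\mu p'$.

**Lemma 2.** *For each $J\ge2$ there is a constant $c_J$ with the following property. If*
$$\chi:=c_Je^{c_J\ell}\big(\Lambda+\mu\ell^2\Lambda^{J-1}\big)\le1,$$
*then $\mathrm{KL}(P_\kappa\|P_0)\le\sqrt\chi$.*

**(2). Embedding the chain in the two models.** Place the odd vectors on disjoint coordinate sets in $\{r+1,\ldots,q\}$, and put
$$\Psi=\sum_{l\text{ odd}}\sqrt{\kappa_l}\,x_{l-1}x_l^T+\sum_{l\text{ even}}\sqrt{\kappa_l}\,x_lx_{l-1}^T .$$

In model (1), take $x_0=e_k\in\mathbb R^p$ and $\kappa_1=\ell$. Place $x_2,x_4,\ldots$, with block law $\pi_1$, on disjoint coordinate sets in $\{r+1,\ldots,p\}$. Let
$$C=\sum_{i\le r}\sqrt{\lambda_i^0}\,e_ie_i^T+\bar n^{-1/2}\Psi .$$
The matrices $Y_l$, transposed for even $l$, are disjoint submatrices of (A.2). The remaining entries are independent of the chain.

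In model (2), take $p'=n$ and Gaussian even vectors. Let $g_1,\ldots,g_r$ be independent standard Gaussian vectors in $\mathbb R^n$, and put $x_0=g_k$ and $\kappa_1=\ell/(2n)$. Let
$$Y=\sum_{i\le r}\sqrt{\lambda_i^0}\,g_ie_i^T+2^{-1/2}\Psi+\Xi .$$
Given the odd vectors, this is model (2) with $A=C^TC$. Here $C$ is obtained from $Y-\Xi$ by replacing $g_1,\ldots,g_r,x_2,x_4,\ldots$ with distinct coordinate vectors. The columns of $Y$ that carry $x_l$ can be generated as $(Y_l+Y_{l+1}^T)/\sqrt2$, with $Y_{J+1}$ pure noise. Hence $Y$ can be simulated from $g_1,\ldots,g_r$ and the chain observations. We condition on the $g_i$. The requirement $\kappa_1\|x_0\|^2\le\ell$ fails with probability at most $2/n\le2c_0\le\gamma/2$.

Let $\Pi_1$ be the resulting prior with the last link at full strength, and $\Pi_0$ the prior with $\kappa_J=0$. The rank is at most $r+\lfloor J/2\rfloor$ under $\Pi_1$, and at most $r+\lfloor(J-1)/2\rfloor$ under $\Pi_0$.

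In suitable orthonormal bases, the nonzero part of $C$ is the direct sum of $\operatorname{diag}(\sqrt{\lambda_i^0})_{i\ne k}$ and a bidiagonal matrix with successive entries $\sqrt{\omega_0},\ldots,\sqrt{\omega_J}$. Here $\omega_0=\lambda_k^0$. For $l\ge1$,
$$\omega_l=\kappa_l\|x_{l-1}\|^2\|x_l\|^2/\bar n\ \text{ in model (1)},\qquad\omega_l=\kappa_l\|x_{l^*}\|^2/2\ \text{ in model (2)},$$
where $l^*$ is the odd member of $\{l-1,l\}$. Thus $\theta$ is a function of $\omega=(\omega_1,\ldots,\omega_J)$.

**Lemma 3.** *Let $J\le2w+1$. There is a constant $c>0$ such that on $[0,c]^J$ the eigenvalue conditions in (3) hold, and each $\partial\theta/\partial\omega_l$ has a fixed sign and satisfies $|\partial\theta/\partial\omega_l|\asymp\omega_1\cdots\omega_{l-1}$.*

Below we always have $t'\le\bar t$. Hence $\omega_l\lesssim\eta\le\sqrt{c_0}$ for $l\ge1$, and Lemma 3 applies.

**(3). The term $\beta_0$.** This is the classical construction [1, 5]. Take $J=1$, $s'=s-r$, $B=\lfloor(q-r)/s'\rfloor$ and $\ell=\delta\log(1+\sqrt q/s')$ with $\delta\le1$. In this step only, let the blocks of $x_1$ be uniform on $\{\pm e_1,\ldots,\pm e_B\}$.

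We have $B\ge q/\{2(r+1)s'\}$ and $\cosh\ell-1\le\delta^2q/(2s'^2)$. The chi-squared divergence of $Y_1$ from pure noise is therefore at most
$$\{1+(\cosh\ell-1)/B\}^{s'}-1\le e^{(r+1)\delta^2}-1 .$$
Also, $\omega_1$ is deterministic and $\omega_1\asymp s'\ell/n\gtrsim\delta\beta_0$. For a small constant $\delta$, Lemma 3 gives separation of order $\beta_0$. Both priors are supported on $\mathcal A_0$.

**(4). The higher terms are undetectable.** Fix $1\le j\le2w$, and suppose that
$$\beta_j\ge L\max_{i<j}\beta_i\tag{A.3}$$
for a large constant $L>4$, which will be chosen last. Since $h(t_j)\le n$, this implies $L\le t_j/t_0\le s_j/s_0\le\sqrt{p\wedge q}$. If $s\le q^{1/4}$, we would have $t_j/t_0\le\log(1+q)/\log(1+q^{1/4})\le4$. Hence $p,q\ge L^2$ and $s\ge\sqrt L$.

Take
$$J=j+1,\qquad s'=\Big\lfloor\frac s{2w+2}\Big\rfloor,\qquad B=\Big\lfloor\frac qs\Big\rfloor,\qquad\ell=\delta\log(1+s_j/s).$$
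In model (1), take $p'=\lfloor p/(2w)\rfloor$. For large $L$, the vectors fit in the available coordinates and $A$ has at most $s$ nonzero rows. Both priors are supported on $\mathcal A_w$. If $j\le2w-1$, then $\Pi_0$ is supported on $\mathcal A_{w-1}$.

We have $s'B\asymp q$, $p'\asymp p$, and $\delta t_j\lesssim t'\le\delta t_j\le s_j$. It follows that
$$\Lambda\lesssim\frac{h(t')^2}{pq}\le\frac{t'}{s_j},\qquad\mu\ell^2\Lambda^j\lesssim\frac{t'^2}q\Big(\frac{h(t')^2}{pq}\Big)^j=\Big(\frac{b_j(t')}{b_j(s_j)}\Big)^2\le\frac{t'}{s_j}.$$
With $u=s_j/s$ and $c_J\delta\le1/2$, we obtain
$$\chi\lesssim\delta\,\frac{(1+u)^{1/2}\log(1+u)}u\le\delta .$$
Fix $\delta$ small, independently of $L$. Lemma 2 and Pinsker's inequality then put the two laws of the data within $\gamma$ in total variation.

**(5). The higher terms separate the target.** For each non-Gaussian layer, $\|x_l\|^2$ is binomial with parameters $(n_l,1/2)$. By Chebyshev's inequality, with probability at least $1-\gamma$, all such layers satisfy
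$$\big|2\|x_l\|^2/n_l-1\big|\le\sqrt{J/(\gamma n_l)}\le1/2 .$$
We work on this event. Let $\bar\omega_l$ be the value of $\omega_l$ under $\Pi_1$ when these squared norms are replaced by their means. Then $\bar\omega_1\asymp t'/n$, and $\bar\omega_l\asymp h(t')/n$ for $l\ge2$. By Lemma 3,
$$|\theta(\omega_1,\ldots,\omega_J)-\theta(\omega_1,\ldots,\omega_{J-1},0)|\gtrsim\bar\omega_1\cdots\bar\omega_J\gtrsim\beta_j.\tag{A.4}$$
Put $\theta_*=\theta(\bar\omega_1,\ldots,\bar\omega_{J-1},0)$. Lemma 3 and the mean value theorem also give
$$|\theta(\omega_1,\ldots,\omega_{J-1},0)-\theta_*|\lesssim\frac{b_0(t_j)}{\sqrt s}+\mathbf 1\{j\ge2\}\frac{b_1(t_j)}{\sqrt p}.\tag{A.5}$$

The function $x\mapsto x\log(1+\sqrt q/x)$ is increasing, so
$$t_j/\sqrt s\le\sqrt s\log(1+q/s)\le2\sqrt s\log(1+\sqrt q/\sqrt s)\le2t_0 .$$
For the second term of (A.5), put $z=s_j/s_1\ge1$. The ratio $b_1(zt)/b_1(t)$ is nondecreasing in $t$. Since $t_j\le zt_1$ and $t_1\le s_1$,
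$$\frac{b_1(t_j)}{\beta_1}\le\frac{b_1(s_j)}{b_1(s_1)}=\frac{s_jh(s_j)}{q\sqrt p}\le\sqrt p .$$
Thus (A.5) is $\lesssim\max_{i<j}\beta_i\le\beta_j/L$. The constants in these bounds do not depend on $L$. For large $L$, (A.4) therefore shows that the priors are $\Delta$-separated with $\Delta\asymp\beta_j$.

**(6). Conclusion.** Choose $j\in\{0,\ldots,2w\}$ to maximize $L^{-j}\beta_j$. Either $j=0$ or (A.3) holds, and $\beta_j\ge L^{-2w}\max_{i\le2w}\beta_i$. This proves (8) and the statement on estimators. Maximizing over $j\le2w-1$ instead proves (c), because the length bound holds under $\Pi_0$.

Finally, $\min\{b_j(\bar t),\nu_j\}=b_j(\bar t\wedge s_j)$, and $b_j(zt)\le z^{j+1}b_j(t)$ for $z\ge1$. Since $t_j\ge(s\wedge s_j)\log2$, part (a) follows from (8) and Theorem 1. If $s_j\le s/\zeta$, then $t_j\gtrsim\zeta s_j$. If $s_j\ge sq^\zeta$, then $t_j\gtrsim\zeta\bar t$. This gives (b) and completes the proof of Theorem 2.

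### A.3 Proof of Theorem 3

We work on the event of Lemma 1. By (5), $|y^T(S_0-A)x|\lesssim\epsilon\|x\|\|y\|$ whenever $y$ is $2s$-sparse and $x$ is $s$-sparse or equal to $a$.

**(1). Screening.** If a nonzero row $i$ of $A$ lies outside $I_0$, then $I_0$ contains a zero row, so $A_{ii}\lesssim\sqrt{\log q/n}$. Since $A$ is positive semidefinite,
$$\xi:=\|\bar S-A\|\lesssim\epsilon+\Big(\sum_{i\notin I_0}A_{ii}\Big)^{1/2}\lesssim\sqrt{c_0}.$$
For small $c_0$, the Davis–Kahan theorem gives $|u_k^Tv_k|\ge1/2$.

**(2). The subspace.** Each $Ax_i$ is $s$-sparse. Hence
$$\|x_{i+1}-Ax_i\|\le2\max_{|I|\le2s}\|\{(S_0-A)x_i\}_I\|\lesssim\epsilon\|x_i\|,$$
and so $\|x_i-A^ix_0\|\lesssim\epsilon$ for $i\le r+w$. Consider the polynomials
$$\phi(z)=\frac z{\lambda_k}\prod_{i\le r+w,\ i\ne k}\frac{z-\lambda_i}{\lambda_k-\lambda_i},\qquad\psi(z)=\frac{1-\phi(z)}{\lambda_k-z}.$$
They have bounded coefficients and degree at most $r+w$, and $\phi(A)=v_kv_k^T$. Put $y=\psi(A)a$ and, in this proof, $Q=I-P$. Since $v_k=\phi(A)u_k/(u_k^Tv_k)$, we obtain
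$$\|Qv_k\|+\|Qy\|\lesssim\epsilon,\qquad(\lambda_kI-A)y=a-(a^Tv_k)v_k .$$

**(3). The bias.** Let $(\bar\lambda,\bar v)$ be the $k$th eigenpair of $PAP$. By interlacing, $\lambda_i(PAP)\le\lambda_i$ for all $i$, and $\lambda_i(PAP)\ge\lambda_i-2\xi$ for $i\le k$. All eigenvalues of $PAP$ other than $\bar\lambda$ are thus at distance at least $1/(2K)$ from both $\bar\lambda$ and $\lambda_k$.

Since $(PAP-\lambda_kI)Pv_k=-PAQv_k$, the vector $d=\bar v-v_k$ satisfies $\|d\|\lesssim\epsilon$ for a suitable sign of $\bar v$. Moreover,
$$\bar\lambda-\lambda_k=d^T(A-\lambda_kI)d,$$
$$a^Td=-\tfrac12(a^Tv_k)\|d\|^2+(\lambda_k-\bar\lambda)y^T\bar v+(Qy)^T(\lambda_kI-A)d .$$
Both quantities are $O(\epsilon^2)$.

**(4). Conclusion.** The projection $P$ has bounded rank and is independent of $S_1$. By (A.1), $\|P(S_1-A)P\|\lesssim n^{-1/2}$ except with probability $\alpha/2$. Weyl's inequality and the Davis–Kahan theorem now give (a).

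For (b), if $s\log q=O(\sqrt n)$, then (a) applies for large $n$ and gives length $O(n^{-1/2})$. Conversely, if $\mathcal L_w=O(n^{-1/2})$, then (8) gives $s\log(1+\sqrt q/s)=O(\sqrt n)$. As $\sqrt q\gg\sqrt n$, this forces $s=O(\sqrt n)$. The logarithm is then of order $\log q$. This completes the proof of Theorem 3.

### A.4 Proof of Proposition 1

The matrices $A'$ and $\widetilde A$ are supported on $I\times I$ for some set $I$ with $|I|\le2s$. Applying (5) to both gives $\|A'-\widetilde A\|\lesssim\epsilon$. Since $Q\widetilde A=0$, we get $\|QA'W\|\lesssim\epsilon$.

Let $x\in\ker\widetilde A$ be a unit vector. Restricting $x$ to $I$ keeps it in $\ker\widetilde A$ and leaves $x^TA'x$ unchanged. To bound $x^TA'x$, we may therefore assume that $x$ is supported on $I$. Then (5) gives
$$x^TA'x\le c_1\big(\epsilon\sqrt{x^TA'x}+2\eta\big),$$
so $x^TA'x\lesssim\epsilon^2+\eta\lesssim\eta$. Hence $\|QA'Q\|\lesssim\eta$. Finally, $M_j(A')=(QA'W)^T(QA'Q)^j(QA'W)$ has norm $\lesssim\epsilon^2\eta^j=b_j(\bar t)$. This completes the proof of Proposition 1.

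### A.5 Proof of Proposition 2

Since $W$ has at most $r+w+1$ columns, it suffices to bound each entry. The claim for $\widehat G$ follows from (A.1).

Let $x_0$ and $y$ be columns of $W$. Put $x_i=QS_ix_{i-1}$ and $y_i=(QA)^{j+2-i}y$. The corresponding entry of $\widehat M_j-M_j(A)$ telescopes as
$$\sum_{i=1}^{j+2}y_i^T(S_i-A)x_{i-1}.$$
The vectors $y_i$ are nonrandom and bounded, and $x_{i-1}$ is independent of $S_i$. By (A.1), the second moment of this sum is $\lesssim n^{-1}\max_{i\le j+1}\phi_i$, where $\phi_i=\mathbb E\|x_i\|^2$.

Put $\psi_i=\mathbb E\,x_i^TAx_i$ and $g=1+pq/n^2$. Sum the first bound in (A.1) over an orthonormal basis, and use $\operatorname{tr}A\lesssim1$. This gives
$$\phi_{i+1}\lesssim g\phi_i+(q/n)\psi_i .$$
Next, $x_{i+1}^TAx_{i+1}=\sum_l\lambda_l\{(Qv_l)^TS_{i+1}x_i\}^2$ has at most $r+w$ nonzero terms, and $\|Ax\|^2\le Kx^TAx$. Therefore
$$\psi_{i+1}\lesssim\psi_i+\phi_i/n .$$
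We have $\phi_0=1$, $\psi_0\le K$ and $1+q/n^2\le g\le1+q/n$. Induction yields $\phi_i\lesssim(1+q/n)g^{i-1}$ and $\psi_i\lesssim g^{i-1}$ for $i\ge1$.

The second moment is thus $\lesssim n^{-1}(1+q/n)g^j$. This is $\lesssim n^{-1}$ if $q\le n$, and $\lesssim\nu_0^2+\nu_j^2$ otherwise. This completes the proof of Proposition 2.

### A.6 Proof of Proposition 3

Let $\delta$ denote the right-hand side of the claim. Call a quantity *stable* if its values at $A$ and $A'$ are bounded and differ by $O(\delta)$. Sums and products of boundedly many stable quantities are stable.

**(1). Low moments.** Put $T_i=W^TA^iW$. Insert $I=WW^T+Q$ between consecutive factors of $A$. This writes $T_i$ as a sum of products of $G,M_0,\ldots,M_{i-2}$. Hence $T_i$ is stable for $i\le2w+2$.

**(2). Higher moments.** Let $U=WV$ contain the $r$ leading eigenvectors of $\widetilde A$. By Proposition 1, $U^TAU=V^TGV\succeq(2K)^{-1}I$, and the same holds for $A'$. Thus $\Theta=V(V^TGV)^{-1}V^T$ is stable.

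Put $R=A-AW\Theta W^TA$. Then $R=A^{1/2}(I-P_U)A^{1/2}$, where $P_U$ projects onto the $r$-dimensional space $\operatorname{range}(A^{1/2}U)$. Consequently $0\preceq R\preceq A$ and $\operatorname{rank}R\le w$. Define $R'$ from $A'$ in the same way. Expanding $R^j$ shows that
$$F_j:=W^TAR^jAW=T_{j+2}+(\text{a fixed polynomial in }\Theta,T_2,\ldots,T_{j+1}).\tag{A.6}$$

Let $j\ge2w+1$, and suppose that $T_1,\ldots,T_{j+1}$ are stable. By (A.6), so are $F_0,\ldots,F_{j-1}$. Let $\varrho_i$ and $\varrho_i'$ be the $w$ largest eigenvalues of $R$ and $R'$. The polynomial
$$z^{j-2w}\prod_{i\le w}(z-\varrho_i)(z-\varrho_i')$$
is monic of degree $j$, has bounded coefficients, and annihilates both $R$ and $R'$. It expresses $F_j$ as the same linear combination of $F_0,\ldots,F_{j-1}$ at $A$ and at $A'$. Hence $F_j$ is stable, and by (A.6) so is $T_{j+2}$. By induction, $T_i$ is stable for all $i\le2(r+w)$.

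**(3). Isolating the target.** Let
$$\phi(z)=z\prod_{i\le r+w,\ i\ne k}(z-\lambda_i)(z-\lambda_i').$$
Since $\|A-A'\|\lesssim\epsilon$, Weyl's inequality and (3) give $|\phi(\lambda_k)|\gtrsim1$. Put $u=W^Tv_k$ and $u'=W^Tv_k'$, with signs chosen so that $u^Tu'\ge0$. From $\lambda_k\|Qv_k\|^2\le\|QAQ\|\lesssim\eta$ we get $\|u\|^2\ge1/2$.

Applying step (2) to the polynomials $(z-\lambda_k')\phi(z)$ and $\phi(z)$ gives
$$\|(\lambda_k-\lambda_k')\phi(\lambda_k)uu^T\|\lesssim\delta,\qquad\|\phi(\lambda_k)uu^T-\phi(\lambda_k')u'u'^T\|\lesssim\delta .$$
The first bound yields $|\lambda_k-\lambda_k'|\lesssim\delta$. The second then yields $\|uu^T-u'u'^T\|\lesssim\delta$. Since $\|uu^T-u'u'^T\|\ge\frac12\|u-u'\|\|u+u'\|$, we have $\|u-u'\|\lesssim\delta$. Finally, $a^Tv_k=(W^Ta)^Tu$. This completes the proof of Proposition 3.

## B Some key lemmas and their proofs

### B.1 Proof of Lemma 1

In model (1), $S_i$ is the symmetric part of $(C+\Gamma)^T(C+\Gamma')$. Here $\Gamma$ and $\Gamma'$ are independent, and $\Gamma x$ and $\Gamma'x$ have law $N\big(0,\,m\,x^T\Sigma_ex\,(X^TX)^{-1}\big)$. This covariance is $\lesssim n^{-1}\|x\|^2I_p$. Hence
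$$\operatorname{Var}\{(Cx)^T\Gamma y\}\lesssim x^TAx\,\|y\|^2/n,\qquad\operatorname{Var}\{(\Gamma x)^T\Gamma'y\}\lesssim p\|x\|^2\|y\|^2/n^2,$$
which gives (A.1).

For unit vectors $u,x,y$, the variable $u^T(\Gamma+\Gamma')x$ is centered normal with variance $O(1/n)$. The variable $(\Gamma x)^T\Gamma'y$ is a sum of $p$ independent products of standard normals, with weights $O(1/n)$. By the Gaussian tail bound and Bernstein's inequality, they are respectively $\lesssim\sqrt{t/n}$ and $\lesssim(\sqrt{pt}+t)/n$ in absolute value, with probability at least $1-4e^{-t}$.

The vectors in (5) lie in at most $e^{3\bar t}$ subspaces of dimension at most $3s+1$. Take a union bound over $1/4$-nets of their unit spheres, and over a $1/4$-net for $u$ in $\operatorname{range}(C)$, with $t$ a large multiple of $\bar t$. Since
$$x^T(S_0-A)x=(Cx)^T(\Gamma+\Gamma')x+(\Gamma x)^T\Gamma'x,$$
this proves (5) for $A$. Using coordinate vectors and $t\asymp\log q$ gives the diagonal bound.

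In model (2), for unit $x$ and $y$, the variable $x^T(S_i-A)y$ is an average of order $n$ independent centered variables with bounded subexponential norm. Here $p=n$ and $\eta=\epsilon$, and the same argument applies. This completes the proof of Lemma 1.

### B.2 Lemma 4 and its proof

Consider the chain experiment with any $\tau\in[0,\kappa]$. Let $\langle\cdot\rangle$ denote expectation over two independent draws $x,x'$ from the posterior given $Y_1,\ldots,Y_J$. Put
$$N_l=x_l^Tx_l',\qquad y_l=\kappa_lN_{l-1}+\kappa_{l+1}N_{l+1},$$
where $N_0=\|x_0\|^2$ and terms with index $J+1$ vanish.

Fix a layer $l\ge1$ with blocks $\xi_1,\ldots,\xi_{n_l}$. Let $\Phi(y)=\mathbb E\exp(y\,\xi^T\xi')$ for two independent blocks drawn from the *prior*. Thus
$$\Phi(y)=1+\frac{\cosh y-1}{4B}\ \text{ for }\pi_B,\qquad\Phi(y)=(1-y^2)^{-1/2}\ \text{ for }N(0,1).$$

**Lemma 4** (Cavity inequality). *Let $I$ be a set of blocks of layer $l$, with $|I|\le2$ if a neighboring layer is Gaussian. For all integers $m_i\ge1$,*
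$$\mathbb E\Big\langle\prod_{i\in I}(\xi_i^T\xi_i')^{m_i}\Big\rangle\le2^{|I|}\,\mathbb E\Big\langle\prod_{i\in I}\Phi^{(m_i)}(y_l)\Big\rangle .$$

*Proof.* Let $H$ be the concatenation of $\sqrt{\kappa_l}\,x_{l-1}$ and $\sqrt{\kappa_{l+1}}\,x_{l+1}$, so that $H^TH'=y_l$. Block $i$ enters the data only through $V_i=\xi_iH^T+\Xi$, which collects its columns of $Y_l$ and its rows of $Y_{l+1}$.

When Gaussian layers are present, $t'\le p'$ gives $\kappa s'\le1/16$. Then $\|H\|^2\le1/8$ for even $l$, and $\mathbb Ee^{2\|H\|^2}<\infty$ for odd $l$. These bounds justify the interchanges of sums and integrals below.

Let $\mathcal D$ be the data with $(V_i)_{i\in I}$ removed, and let $\langle\cdot\rangle_-$ denote the posterior given $\mathcal D$. Under it, the blocks in $I$ are independent of $H$ and follow their prior. Put
$$\mathcal E(\xi,H,V)=\exp\big(\xi^TVH-\|\xi\|^2\|H\|^2/2\big),\qquad F=\bigotimes_{i\in I}\xi_i^{\otimes m_i}.$$
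Bayes' formula gives $\langle F\rangle=\mathcal N/\mathcal Z$, where
$$\mathcal N=\Big\langle\bigotimes_{i\in I}\mathbb E_\xi\big[\xi^{\otimes m_i}\mathcal E(\xi,H,V_i)\big]\Big\rangle_-,\qquad\mathcal Z=\Big\langle\prod_{i\in I}\mathbb E_\xi\,\mathcal E(\xi,H,V_i)\Big\rangle_- .$$
Each factor in $\mathcal Z$ is at least $1/2$. For $\pi_B$ this is due to the atom at zero. For a Gaussian block, the factor is at least $(1+\|H\|^2)^{-1/2}$.

Also, $\mathcal Z$ is the conditional density of $(V_i)_{i\in I}$ given $\mathcal D$, with respect to the standard Gaussian measure $\mathsf G$. Since
$$\int\mathcal E(\xi,H,V)\,\mathcal E(\xi',H',V)\,d\mathsf G(V)=\exp(\xi^T\xi'\,H^TH'),$$
the left-hand side of the lemma equals
$$\mathbb E\|\langle F\rangle\|^2=\mathbb E\int\frac{\|\mathcal N\|^2}{\mathcal Z}\,d\mathsf G\le2^{|I|}\,\mathbb E\int\|\mathcal N\|^2d\mathsf G=2^{|I|}\,\mathbb E\Big\langle\prod_{i\in I}\Phi^{(m_i)}(H^TH')\Big\rangle_- .$$
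Here tensors carry the Euclidean norm.

The last product is a power series in $H^TH'$ with nonnegative coefficients. For each $m$, Jensen's inequality gives
$$\mathbb E\langle(H^TH')^m\rangle_-=\mathbb E\|\mathbb E(H^{\otimes m}\mid\mathcal D)\|^2\le\mathbb E\langle(H^TH')^m\rangle .$$
We may therefore replace $\langle\cdot\rangle_-$ by $\langle\cdot\rangle$. This completes the proof of Lemma 4.

### B.3 Proof of Lemma 2

Put $\mu_l=\mu$ for odd $l$ and $\mu_l=p'$ for even $l$, so that $\kappa^2\mu_l\mu_{l+1}=\Lambda$. Call the even layers *tame* if $t'\le p'$, and the odd layers tame if $t'>p'$. We bound exponential moments of $N_l$ in tame layers and second moments in the others. All bounds are uniform in $\tau\in[0,\kappa]$.

**(1). Tame layers.** Put $u=4\kappa$. Let $\varphi$ be the maximum of $\Phi''$ within distance $u$ of the interval $[-\sup|y_l|,\,\sup|y_l|]$.

If $t'\le p'$, then $\kappa s'\le1/16$ and $\kappa^2s'p'=\ell/256$. Thus $|y_l|\le2\kappa s'\le1/8$, $u\le1/4$ and $\varphi\le2$.

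If $t'>p'$, then $\kappa=\ell/(16p')$. Thus $|y_l|\le2\ell=32\kappa p'$, $u\le\ell$ and $\varphi\le e^{3\ell}/B$.

For large $c_J$, the hypothesis implies $256e^{3\ell}\Lambda\le1$. In both cases, therefore,
$$n_l\varphi\le2e^{3\ell}\mu_l,\qquad n_l\varphi u^2\le1+\ell,\qquad2n_l\varphi u|y_l|\le1+\ell.\tag{B.1}$$

Expand $e^{uN_l}=\prod_i\{1+\sum_{m\ge1}u^m(\xi_i^T\xi_i')^m/m!\}$, keep the even powers of $u$, and apply Lemma 4 to each term. This gives
$$\mathbb E\langle\cosh uN_l\rangle\le\frac12\sum_\pm\mathbb E\big\langle[1+2\{\Phi(y_l\pm u)-\Phi(y_l)\}]^{n_l}\big\rangle=\frac12\sum_\pm\mathbb E\big\langle(1+d_0\pm d_1)^{n_l}\big\rangle,$$
where
$$d_0=\Phi(y_l+u)+\Phi(y_l-u)-2\Phi(y_l),\qquad d_1=\Phi(y_l+u)-\Phi(y_l-u).$$
Since $\Phi$ is even and convex, $0\le d_0\le\varphi u^2$ and $|d_1|\le2\varphi u|y_l|$. The binomial theorem and (B.1) then yield
$$\mathbb E\langle\cosh uN_l\rangle\le e^{n_l\varphi u^2}\,\mathbb E\langle\cosh(2n_l\varphi uy_l)\rangle\le e^{2+2\ell}.\tag{B.2}$$

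Define
$$z_l=\frac{\mathbb E\langle\cosh4\kappa N_l\rangle-1}{8\kappa^2\mu_l}\ \text{ for tame }l,\qquad z_l=\frac{\mathbb E\langle N_l^2\rangle}{\mu_l}\ \text{ otherwise},$$
and $z_0=z_{J+1}=0$. These numbers are finite, and $\mathbb E\langle N_l^2\rangle\le\mu_lz_l$ for $1\le l\le J$. Consequently,
$$\mu_l\,\mathbb E\langle y_l^2\rangle\le2\mu\ell^2\mathbf 1\{l=1\}+2\Lambda(z_{l-1}+z_{l+1}).$$
Apply the inequality $e^x\cosh y-1\le e^{x+|y|}(x+y^2)$, valid for $x\ge0$, to the middle expression in (B.2). Together with (B.1), it gives
$$z_l\le D\big[1+\mu\ell^2\mathbf 1\{l=1\}+\Lambda(z_{l-1}+z_{l+1})\big],\tag{B.3}$$
where $D=ce^{c\ell}$ for a large absolute constant $c$.

**(2). The other layers.** These have block law $\pi_B$ or $\pi_1$. Expanding $N_l^2$ and using Lemma 4 with $|I|\le2$ gives
$$z_l\le\tfrac12\mathbb E\langle\cosh y_l\rangle+\tfrac14\mu_l\,\mathbb E\langle\sinh^2y_l\rangle\le1+\psi_l+\mu_l\psi_l,$$
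where $\psi_l=\mathbb E\langle\cosh2y_l\rangle-1$. By convexity,
$$\psi_l\le\tfrac12\sum_\pm\big(\mathbb E\langle\cosh4\kappa N_{l\pm1}\rangle-1\big).$$
Here the term for layer $0$ is read as $\cosh4\ell-1\le8\ell^2e^{4\ell}$, and the term for layer $J+1$ is zero.

The random neighbors of layer $l$ are tame. So (B.2) gives $\psi_l\le e^{2+4\ell}$, and the definition of $z_{l\pm1}$ gives
$$\mu_l\psi_l\le4e^{4\ell}\mu\ell^2\mathbf 1\{l=1\}+4\Lambda(z_{l-1}+z_{l+1}).$$
Thus (B.3) holds for every layer.

**(3). Decay along the chain.** For large $c_J$, we have $2D\Lambda\le1/2$. Let $\mathcal P$ be the adjacency matrix of the path on $\{1,\ldots,J\}$. The row sums of $\mathcal P^m$ are at most $2^m$, and $(\mathcal P^m)_{l1}=0$ for $m<l-1$. Iterating (B.3) therefore gives
$$z_l\le2D\big\{1+\mu\ell^2(2D\Lambda)^{l-1}\big\}.\tag{B.4}$$

**(4). The last link.** For a square-integrable signal $U$ and $V_\tau=\sqrt\tau\,U+\Xi$, the I-MMSE identity [8] states that
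$$I(U;V_\kappa)=\frac12\int_0^\kappa\mathbb E\|U-\mathbb E(U\mid V_\tau)\|_F^2\,d\tau .$$
The divergence of the law of $V_\kappa$ from that of $\Xi$ equals $\frac\kappa2\mathbb E\|U\|_F^2-I(U;V_\kappa)$. Apply this to $U=x_{J-1}x_J^T$ conditionally on $Y_1,\ldots,Y_{J-1}$, whose law does not depend on $\tau$. By the Cauchy–Schwarz inequality,
$$\mathrm{KL}(P_\kappa\|P_0)=\frac12\int_0^\kappa\mathbb E_\tau\langle N_{J-1}N_J\rangle\,d\tau\le\frac12\sup_\tau\sqrt{\Lambda z_{J-1}z_J}.$$
By (B.4), the square of this quantity is at most
$$(2D)^{2J}\big(\Lambda+\mu\ell^2\Lambda^{J-1}\big)\big(1+\mu\ell^2\Lambda^{J-1}\big).$$
The last factor is at most $2$, so the product is at most $\chi$ for large $c_J$. This completes the proof of Lemma 2.

### B.4 Proof of Lemma 3

The matrix $C$ is within $2\sqrt c$ of its value at $\omega=0$. For small $c$, the eigenvalues of $A$ are therefore within $1/4$ of $r,r-1,\ldots,1,0,0,\ldots$. As $K\ge r+1\ge2$, the eigenvalue conditions in (3) hold.

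Put $f_{J+1}=0$ and $f_l(z)=\omega_l/\{1-f_{l+1}(z)/z\}$. Let $\mathcal T$ be the symmetric tridiagonal matrix with zero diagonal and off-diagonal entries $\sqrt{\omega_0},\ldots,\sqrt{\omega_J}$. The first diagonal entry of $(xI-\mathcal T)^{-1}$ equals $x\,e_k^T(x^2I-A)^{-1}e_k$. Successive Schur complements give
$$e_k^T(zI-A)^{-1}e_k=\frac1{z-f_0(z)}=\frac{z-f_1(z)}{z\{z-\omega_0-f_1(z)\}} .$$
The pole near $\omega_0$ and its residue yield
$$\lambda_k=\omega_0+f_1(\lambda_k),\qquad(e_k^Tv_k)^2=\frac{\omega_0}{\lambda_k\{1-f_1'(\lambda_k)\}} .$$

By the chain rule,
$$\frac{\partial f_1(z)}{\partial\omega_l}=\omega_1\cdots\omega_{l-1}\,z^{1-l}\,\Upsilon_l(z,\omega),$$
where $\Upsilon_l$ is analytic near $(\omega_0,0)$ and $\Upsilon_l(z,0)=1$. Also, $f_1$ and its first two derivatives in $z$ are $O(\|\omega\|)$. Implicit differentiation gives
$$\frac{\partial\lambda_k}{\partial\omega_l}=\omega_1\cdots\omega_{l-1}\big\{\omega_0^{1-l}+O(\|\omega\|)\big\},$$
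$$\frac{\partial\log(e_k^Tv_k)^2}{\partial\omega_l}=-\omega_1\cdots\omega_{l-1}\big\{l\,\omega_0^{-l}+O(\|\omega\|)\big\}.$$
Since $1\le\omega_0\le r$ and $|e_k^Tv_k|$ is close to one, the claim follows for both targets when $c$ is small. This completes the proof of Lemma 3.
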